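\documentclass[a4paper,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\Sep}{\mathcal{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hull}{\mathrm{Hull}}
\newcommand{\stab}{\mathrm{stab}}

\title{Rotation groups are virtually convex-cocompact in right-angled rotation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Haglund and Wise proved that Coxeter groups virtually embed into right-angled Coxeter groups, and Genevois extended this to rotation groups (or periagroups), with graph products as targets. Their embeddings fail to be convex-cocompact in the presence of higher rank affine parabolic subgroups. We construct embeddings that are always convex-cocompact. In particular, every finitely generated Coxeter group is virtually compact special, and so has a finite-index subgroup acting geometrically on a CAT(0) cube complex.
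\end{abstract}

\tableofcontents

\section{Introduction}

\noindent
Coxeter groups are the groups generated by abstract reflections. In \cite{Mediangle}, Genevois allows the reflection in an edge to be replaced with any group acting simply transitively on a clique. The resulting \emph{rotation groups} are the groups given by the following presentations.

\begin{definition}
Let $\Gamma$ be a simplicial graph, with a non-trivial group $G_u$ attached to each vertex $u$ and an integer $\lambda(u,v)\geq 2$ attached to each edge $\{u,v\}$. Suppose that $G_u$ and $G_v$ have order two whenever $\lambda(u,v)>2$, and write $\mathcal{G}=\{G_u\}$. The \emph{periagroup} $\Pi(\Gamma,\mathcal{G},\lambda)$ is the quotient of the free product of the $G_u$ by the relations $aba\cdots=bab\cdots$, with $\lambda(u,v)$ letters on each side, for all edges $\{u,v\}$ and all non-trivial $a\in G_u$, $b\in G_v$.
\end{definition}

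\noindent
This is a Coxeter group when all the $G_u$ have order two, and it is the graph product $\Gamma\mathcal{G}$ when $\lambda\equiv 2$. A subgroup of a graph product is \emph{gated-cocompact} if it acts with finitely many orbits of vertices on a gated subgraph of the Cayley graph defined by the union of the vertex-groups. In a right-angled Coxeter group, gated means convex, and one speaks of \emph{convex-cocompact} subgroups.

\medskip\noindent
Haglund and Wise \cite{HW10} virtually embedded every finitely generated Coxeter group into a right-angled one, using the cube complex of Niblo and Reeves \cite{NR}. Genevois \cite{Gen24} then virtually embedded every periagroup with $\Gamma$ finite into a graph product. However, the action on the Niblo--Reeves complex is cocompact only when there is no irreducible affine parabolic subgroup of rank $\geq 3$ \cite{CM}, so these embeddings are not gated-cocompact in general. Our main result removes this restriction.

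\begin{thm}\label{thm:Main}
Let $\Pi(\Gamma,\mathcal{G},\lambda)$ be a periagroup with $\Gamma$ finite. Some finite-index subgroup of it is isomorphic to a gated-cocompact subgroup of a graph product $\Psi\mathcal{H}$, where $\Psi$ is finite and each group in $\mathcal{H}$ is isomorphic to a group in $\mathcal{G}$. In particular, this subgroup is a virtual retract of $\Psi\mathcal{H}$.
\end{thm}

\noindent
A virtual retraction is also asserted in \cite{Gen24}. But the criterion of \cite{GenSpecial} from which it is deduced requires finitely many orbits of vertices, and this is what fails for the Niblo--Reeves complex. Theorem~\ref{thm:Main} thus also completes the proof of that assertion. Its main case is that of Coxeter groups.

\begin{thm}\label{thm:Coxeter}
Every finitely generated Coxeter group has a finite-index subgroup isomorphic to a convex-cocompact subgroup of a finitely generated right-angled Coxeter group. Hence it is virtually the fundamental group of a compact special cube complex.
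\end{thm}

\noindent
It was not known whether all Coxeter groups are even virtually cocompactly cubulated; see \cite{HJP}, and also \cite[\S1.3]{FLS}. The closest result is the recent theorem of Cashen, Chu and Tao \cite{CCT} that Coxeter groups are virtually hierarchically hyperbolic groups and are quasi-isometric, not necessarily equivariantly, to CAT(0) cube complexes. Both conclusions follow from Theorem~\ref{thm:Coxeter}, using \cite{BHS} for the first. Here are two further consequences.

\begin{cor}
\leavevmode
\begin{itemize}
\item Every finitely generated Coxeter group has a hereditarily conjugacy separable subgroup of finite index, since it is virtually a virtual retract of a right-angled Artin group \cite{HW08,Min}.
\item Dyer groups, i.e.\ periagroups of finitely many cyclic groups, are virtually compact special, since they have finite index in Coxeter groups \cite{Soergel}.
\end{itemize}
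\end{cor}

\noindent
Passing to a finite-index subgroup is unavoidable, as the group of type $\widetilde{A}_2$ is not cocompactly cubulated \cite{Hagen}. For some affine types, however, our construction cubulates the whole group.

\begin{thm}\label{thm:Equivariant}
Let $W$ be a finitely generated Coxeter group all of whose irreducible affine parabolic subgroups of rank $\geq 3$ have type $\widetilde{B}_n$ or $\widetilde{C}_n$. Then $W$ acts properly and cocompactly on a CAT(0) cube complex. This applies to all finitely generated even Coxeter groups.
\end{thm}

\noindent
Azuelos and Hagen conjecture that a Coxeter group is cocompactly cubulated if and only if it is a hierarchically hyperbolic group \cite[Conjecture~1.5]{AH}. Together with \cite[Theorem~1.5]{CCT}, Theorem~\ref{thm:Equivariant} proves this for Coxeter groups with no parabolic subgroup of type $\widetilde{A}_3$ or $\widetilde{D}_n$. We do not settle these remaining types.

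\medskip\noindent
Let us outline the proof. The walls of the group $\widetilde{A}_2$ have three directions, so its Niblo--Reeves complex is $\mathbb{R}^3$. We would like to discard one direction, but in a larger Coxeter group the offending walls are needed elsewhere. So we keep them and merge them periodically, which replaces $\mathbb{R}^3$ with $\mathbb{R}^2\times[0,1]^M$. Doing this in all affine parabolic subgroups at once groups the walls into tree-like \emph{bundles} (Section~\ref{section:Bundles}). The bundles define a cocompact cubulation (Section~\ref{section:Cocompact}), because the Niblo--Reeves complex only escapes from the group along affine parabolic subgroups (Section~\ref{section:Flats}). To obtain specialness, we carry out the construction inside the right-angled Coxeter group of Haglund and Wise, where stabilisers of bundles are convex-cocompact (Section~\ref{section:Special}). Periagroups are treated in Section~\ref{section:Proof}.

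\medskip\noindent
Several ideas come from earlier work. Merging hyperplanes along a periodic line is modelled on the walls of Wise's cubical small cancellation theory \cite{Wise}. Wise also passes from non-compact to compact special cubulations, for groups hyperbolic relative to virtually abelian subgroups. Congruence subgroups and choices of bases in affine parabolic subgroups are used in \cite{CCT}. The splitting of periagroups in Section~\ref{section:Proof} is that of \cite{Mediangle,Gen24}.

\section{Preliminaries}

\subsection{Median graphs}

\noindent
We identify a CAT(0) cube complex $Z$ with its one-skeleton, a median graph. A hyperplane cuts $Z$ into two convex \emph{halfspaces}, and the endpoints of its edges span a convex subgraph, its \emph{carrier}. It \emph{crosses} a subgraph if it separates two of its vertices. Two distinct hyperplanes are \emph{transverse} if each halfspace of one meets each halfspace of the other, and \emph{disjoint} otherwise. They are \emph{in contact} if their carriers meet. If $e$ and $f$ are disjoint, the carrier of $f$ lies in a halfspace of $e$, and we say that $f$ lies there. We write $\Sep(x,y)$ for the set of hyperplanes separating two vertices, and $d(x,e)$ for the distance from $x$ to the carrier of $e$. The following facts are standard.
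\begin{itemize}
\item The distance between two convex subgraphs is the number of hyperplanes separating them. Finitely many pairwise intersecting convex subgraphs have a common vertex (the Helly property).
\item The hyperplanes crossing the convex hull of a set of vertices are those separating two of these vertices. Hyperplanes crossing a convex subgraph are transverse in it if and only if they are transverse in $Z$.
\item Pairwise disjoint hyperplanes in $\Sep(x,y)$ form a \emph{chain}, ordered from $x$ to $y$. If all chains have at most $n$ elements, then $d(x,y)\leq n\dim Z$.
\item A family of bipartitions of a set, finitely many of which separate any two points, has a \emph{cubulation} \cite{Nica}. This is a median graph whose hyperplanes correspond to the bipartitions, with the same separation and transversality relations.
\end{itemize}

\begin{definition}
A \emph{line} is the set of hyperplanes crossing a convex bi-infinite path.
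\end{definition}

\noindent
We enumerate a line as $(\beta_i)_{i\in\mathbb{Z}}$, in either order along the path, and call $|i-j|$ the \emph{gap} between $\beta_i$ and $\beta_j$. The $\beta_i$ are pairwise disjoint, and the hyperplanes separating $\beta_i$ from $\beta_j$ are exactly the $\beta_l$ with $l$ strictly between $i$ and $j$. The halfspace of $\beta_i$ containing $\beta_{i+1}$ is \emph{beyond} $\beta_i$, and the other one is \emph{before} it. Each vertex lies between $\beta_i$ and $\beta_{i+1}$ for a unique $i$, its \emph{coordinate} along the line.

\subsection{Special actions}

\noindent
We identify the right-angled Coxeter group $C(\Psi)$ of a finite graph $\Psi$ with its Cayley graph, which is median. Each hyperplane has a label in $V(\Psi)$ and an associated reflection. Two distinct hyperplanes are transverse if and only if their reflections commute.

\medskip\noindent
Call an action of a group $G$ on a median graph $Y$ \emph{special} if it has finitely many orbits of hyperplanes and if, for all hyperplanes $e,f$ in contact,
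\begin{itemize}
\item $f\notin Ge$;
\item if $e$ and $f$ are disjoint, then no $G$-translate of $f$ is transverse to $e$.
\end{itemize}

\begin{thm}[\cite{HW08}]\label{thm:HW}
Let $G$ act specially on $Y$ and fix a vertex $o\in Y$. Let $\Psi$ be the graph whose vertices are the orbits of hyperplanes, two orbits being adjacent when they have transverse representatives. Reading the orbits of the hyperplanes crossed by paths from $o$ defines an isomorphism $\iota$ from $Y$ onto a convex subgraph of $C(\Psi)$. It is equivariant with respect to the homomorphism $g\mapsto\iota(go)$.
\end{thm}

\noindent
Indeed, $\iota$ is well defined because $Y$ is simply connected, and the two conditions say that it is a local isometry. We also need the following case of \cite[Theorem~A.1]{Reyes}; see also \cite[Theorem~1.1]{Shepherd}.

\begin{thm}[Reyes]\label{thm:Reyes}
The product of two convex-cocompact subgroups of $C(\Psi)$ is closed in the profinite topology.
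\end{thm}

\subsection{Graph products}

\noindent
Let $\Psi\mathcal{H}$ be a graph product with vertex-groups $H_p$. A connected induced subgraph $\Omega$ of its Cayley graph is gated if and only if it satisfies the following conditions \cite[Proposition~6.5]{Mediangle}.
\begin{itemize}
\item[(G1)] If $z,za\in\Omega$ with $a\in H_p\setminus\{1\}$, then $zH_p\subset\Omega$.
\item[(G2)] If $z,za,zb\in\Omega$ with $a\in H_p$, $b\in H_q$ and $p,q$ adjacent, then $zab\in\Omega$.
\end{itemize}

\begin{lemma}[{\cite[\S3.3]{GenSpecial}}]\label{lem:Retract}
Gated-cocompact subgroups are virtual retracts.
\end{lemma}

\begin{proof}
We recall the canonical completion argument. Let $K$ act with finitely many orbits of vertices on a gated subgraph $\Omega$. After conjugating, $1\in\Omega$. For $z\in\Omega$ and $a\in H_p$, set $z\ast a=za$ if $zH_p\subset\Omega$ and $z\ast a=z$ otherwise. By (G1) and (G2), this defines a right action of $\Psi\mathcal{H}$ on the vertices of $\Omega$, which commutes with the left action of $K$. So $K^+=\{g\mid 1\ast g\in K\}$ is a subgroup of finite index, and $g\mapsto 1\ast g$ is a homomorphism $K^+\to K$. It is the identity on $K$, because every $k\in K$ labels a path in $\Omega$ starting at $1$.
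\end{proof}

\subsection{Coxeter groups}

\noindent
Until Section~\ref{section:Proof}, $(W,S)$ is a fixed Coxeter system with $S$ finite; see \cite{Davis,Caprace} for background. Elements of $W$ are called \emph{chambers}. Let $B$ be the Tits form, given on simple roots by $B(\alpha_s,\alpha_t)=-\cos(\pi/m_{st})$. We identify a root $\alpha$ with the halfspace $\{w\in W\mid w^{-1}\alpha>0\}$. A \emph{wall} is a pair $e=\{\pm\alpha\}$, and $r_e$ denotes its reflection.

\medskip\noindent
The cubulation $X$ of $W$ by its walls is the \emph{Niblo--Reeves graph} \cite{NR}. A vertex of $X$ is a choice of one halfspace for each wall such that the chosen halfspaces pairwise meet in $W$ and all but finitely many contain $1$. The graph $X$ is locally finite and finite-dimensional, and it contains the Cayley graph of $W$ isometrically. We identify its hyperplanes with the walls. Two walls $\pm\alpha,\pm\beta$ are transverse if and only if $|B(\alpha,\beta)|<1$, and $B$ takes only finitely many values in $(-1,1)$ on pairs of roots. Two roots are nested if and only if $B(\alpha,\beta)\geq1$.

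\begin{thm}[{Caprace \cite[\S1.3]{Caprace}}]\label{thm:Caprace}
There is a non-decreasing sequence $b_n\to\infty$ with $b_1>1$ such that, for every chain of roots $\alpha_0\subsetneq\dots\subsetneq\alpha_n$ with $n\geq1$, either $B(\alpha_0,\alpha_n)\geq b_n$ or the reflections in all the $\alpha_i$ lie in an irreducible affine parabolic subgroup.
\end{thm}

\section{Flats in Coxeter groups}\label{section:Flats}

\noindent
A \emph{flat} is an irreducible affine parabolic subgroup $P=wW_Jw^{-1}$, rank two being allowed. For each flat, we fix such a coset $\Sigma_P=wW_J$ and identify it with the set of alcoves of the Euclidean space of $P$. The walls crossing $\Sigma_P$ are those whose reflections lie in $P$; we call them the \emph{walls of $P$}. They split into parallel classes, the \emph{lines of $P$}, and walls in distinct lines of $P$ are transverse. An \emph{affine line} is a line of some flat. Let $N$ bound the number of lines of a flat.

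\medskip\noindent
A wall is \emph{orthogonal} to $P$ if its roots are orthogonal to all the roots of $P$, in which case it is transverse to all the walls of $P$. It is \emph{outer} if it is neither a wall of $P$ nor orthogonal to $P$. Let $X_P$ be the set of vertices of $X$ that no outer wall separates from $\Sigma_P$.

\begin{lemma}\label{lem:Flat}
There is a constant $D_0\geq2$ such that the following hold for every flat $P$.
\begin{itemize}
\item[(i)] An outer wall is transverse to fewer than $D_0$ walls in each line of $P$.
\item[(ii)] Changing arbitrarily the coordinates of a vertex $v\in X_P$ along the lines of $P$ yields a vertex of $X_P$. In particular, affine lines are lines of $X$.
\item[(iii)] Let $v\in X_P$. If $e$ is orthogonal to $P$, then $d(v,e)$ does not depend on the coordinates of $v$. If $e$ lies in a line $L$ of $P$, then only walls of $L$ separate $v$ from $e$.
\item[(iv)] The group $P$ preserves $X_P$ and changes only the coordinates of its vertices. If $x\in X_P$ and $y$ are chambers, then $tx$ has the same coordinates as $y$ for some $t\in P$.
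\end{itemize}
Moreover, two distinct affine lines share at most one wall.
\end{lemma}

\begin{proof}
For (i), we may assume that $P=W_J$. The radical of $B$ on the span of the roots of $P$ is spanned by a vector $\delta=\sum_{s\in J}n_s\alpha_s$ with all $n_s>0$. The roots of a line, oriented consistently, are $\epsilon+ic\delta$ for $i\in\mathbb{Z}$, where $c\neq0$. Let $\beta$ be a positive root. If $B(\beta,\delta)\neq0$, the numbers $B(\beta,\epsilon+ic\delta)$ are pairwise distinct, so boundedly many lie in $(-1,1)$. Suppose $B(\beta,\delta)=0$. We have $B(\alpha_s,\delta)\leq0$ for all $s\in S$, with equality only if $s$ lies in $J$ or in the set $J^\perp$ of generators outside $J$ that commute with $J$. So $\beta$ is supported on $J\cup J^\perp$. Its support is connected, hence contained in $J$ or in $J^\perp$, and the wall of $\beta$ is not outer.

\medskip\noindent
For (ii), the halfspaces that $v$ chooses for outer walls contain $\Sigma_P$, so they meet both halfspaces of every wall of $P$. The same is true for orthogonal walls, by transversality. So the new halfspaces pairwise meet. Varying a single coordinate gives a bi-infinite path, which is convex as an intersection of halfspaces.

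\medskip\noindent
For (iii), a wall transverse to $e$ does not separate $v$ from $e$. Neither does an outer wall when $e$ crosses $\Sigma_P$. For (iv), $P$ preserves $\Sigma_P$ and fixes the roots orthogonal to it. A chamber has the coordinates of its projection to $\Sigma_P$, and $P$ is transitive on $\Sigma_P$.

\medskip\noindent
Finally, an intersection of parabolic subgroups is parabolic, and proper parabolic subgroups of a flat are finite. So two disjoint walls belong to at most one flat, and then to a single line of it.
\end{proof}

\noindent
We now show that $X$ escapes from $W$ only along flats.

\begin{lemma}\label{lem:Reflect}
There is a constant $n_0\geq2$ such that, if $x$ is a chamber nearest to a vertex $v\in X$, then every chain of at least $n_0$ walls in $\Sep(x,v)$ lies in an affine line.
\end{lemma}

\begin{proof}
Let $e_0,\dots,e_n$ be a chain from $x$ to $v$, let $\epsilon_i$ be the root of $e_i$ containing $v$, and let $s=r_{e_0}$. The wall $e_0$ separates $v$ from $x$ but not from $sx$, and no other wall fixed by $s$ separates $x$ from $sx$. Since $d(sx,v)\geq d(x,v)$, there is a wall $a\neq sa$ such that $\{a,sa\}$ contains more walls separating $v$ from $sx$ than from $x$. Let $\alpha$ be the root of $a$ with $c:=2B(\alpha,\epsilon_0)>0$, and set $\alpha'=s\alpha=\alpha-c\epsilon_0$.

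\medskip\noindent
Assign to each vertex a pair of signs recording whether it lies in $\alpha$ and in $\alpha'$. The reflection $s$ swaps the two signs. As $\alpha=\alpha'+c\epsilon_0$, no chamber in $\epsilon_0$ has signs $(-,+)$, and no chamber outside $\epsilon_0$ has signs $(+,-)$. By the choice of $a$, the chambers $x$ and $sx$ have different pairs of signs. So $x$ has signs $(-,+)$ and $sx$ has signs $(+,-)$, and then $v$ must have signs $(-,+)$.

\medskip\noindent
Halfspaces containing $v$ pairwise meet in $W$, so there are chambers $y\in\epsilon_n\cap\alpha'$ and $y'\in\epsilon_n\cap(-\alpha)$. Since $\epsilon_n\subset\epsilon_0$, their signs are $(+,+)$ and $(-,-)$. The chambers $sy$ and $sy'$ have these same signs and lie outside $\epsilon_n$. Hence $a$ and $sa$ are both transverse to $e_n$, and
$$c\,B(\epsilon_0,\epsilon_n)=B(\alpha,\epsilon_n)-B(\alpha',\epsilon_n)<2.$$
As $c$ is bounded below by a positive constant, $B(\epsilon_0,\epsilon_n)$ is bounded above. If $n$ is large, Theorem~\ref{thm:Caprace} shows that the $e_i$ are walls of one flat. Being pairwise disjoint, they lie in one of its lines.
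\end{proof}

\begin{prop}\label{prop:Escape}
For all $R,K\geq0$, there exists $K'$ with the following property. Let $x$ be a chamber nearest to a vertex $v\in X$, and suppose that $d(x,v)>K'$. Then there is a flat $P$ such that $x,v\in X_P$, more than $K$ walls of $P$ separate $x$ from $v$, and no outer wall is within distance $R$ of $v$.
\end{prop}

\begin{proof}
For $K'$ large, $\Sep(x,v)$ contains a chain $\mathcal{C}$ of $n>\max(K,n_0+D_0,R+ND_0)$ walls. By Lemma~\ref{lem:Reflect}, it lies in a line $L$ of a flat $P$. Let $b$ be an outer wall. More than $n_0$ walls of $\mathcal{C}$ are disjoint from $b$.

\medskip\noindent
If $b$ separated both $x$ and $v$ from $\Sigma_P$, every wall of $\mathcal{C}$ would be transverse to $b$, as it separates $x$ from $v$ and crosses $\Sigma_P$. If $b$ separated only one of them from $\Sigma_P$, it would form a chain in $\Sep(x,v)$ with the walls of $\mathcal{C}$ disjoint from it. This chain would lie in an affine line, necessarily $L$. Both cases are impossible, so $x,v\in X_P$.

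\medskip\noindent
Suppose that $d(v,b)\leq R$, and let $y$ be a chamber in the carrier of $b$. A wall of $P$ separating $y$ from $v$ is transverse to $b$ or separates $b$ from $v$, so there are at most $R+ND_0$ of them. Choose $t\in P$ such that $tx$ has the coordinates of $y$. Then $d(tx,v)\leq d(x,v)-n+R+ND_0<d(x,v)$, a contradiction.
\end{proof}

\noindent
We record a slight extension of the strong parallel wall theorem \cite[\S1.2]{Caprace}.

\begin{cor}\label{cor:Pairs}
There are finitely many $W$-orbits of pairs of disjoint walls separated by at most one wall.
\end{cor}

\begin{proof}
Given such a pair $e,f$, choose a chamber $x$ and a vertex $v$ within distance $1$ of both walls, with $d(x,v)$ minimal. Since $X$ is locally finite, it suffices to bound $d(x,v)$. If it is large, Proposition~\ref{prop:Escape} with $R=1$ and $K=0$ gives a flat $P$ for which neither $e$ nor $f$ is outer. At most one line of $P$ meets $\{e,f\}$. Choose $t\in P$ such that $tx$ and $v$ have the same coordinate along this line, if there is one. Let $v'$ be obtained by giving $v$ all the coordinates of $tx$. By Lemma~\ref{lem:Flat}, $v'$ is within distance $1$ of $e$ and $f$, and $d(tx,v')<d(x,v)$. This is a contradiction.
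\end{proof}

\section{Bundles of hyperplanes}\label{section:Bundles}

\noindent
In this section, $Z$ is any finite-dimensional median graph.

\begin{definition}
A family $\mathcal{L}$ of lines in $Z$ is \emph{$D$-thin} if
\begin{itemize}
\item a hyperplane transverse to $D$ members of a line in $\mathcal{L}$ is transverse to all of them;
\item two distinct lines in $\mathcal{L}$ share fewer than $D$ hyperplanes.
\end{itemize}
\end{definition}

\noindent
By Lemma~\ref{lem:Flat}, the affine lines form a $D$-thin family in $X$ for every $D\geq D_0$. Fix a $D$-thin family $\mathcal{L}$. In the rest of this section, all lines belong to $\mathcal{L}$.

\begin{lemma}\label{lem:Diverge}
Let $L\neq L'$ be two lines containing a hyperplane $e$, and let $b\in L$ have gap at least $2D$ from $e$. Then every member of $L'$ lies in the halfspace of $b$ containing $e$.
\end{lemma}

\begin{proof}
Write $L=(\beta_i)$ with $e=\beta_0$ and $b=\beta_j$, where $j\geq2D$. Suppose that some $e'\in L'$ equals $b$, is transverse to it, or lies beyond it. Then each of $\beta_1,\dots,\beta_j$ equals $e'$, separates $e$ from $e'$, or is transverse to $e'$. In the first two cases it belongs to $L'$, which happens fewer than $D$ times. So $e'$ is transverse to at least $D$ members of $L$, hence to $e$. This is impossible, since $e,e'\in L'$.
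\end{proof}

\begin{definition}
Fix an even integer $M\geq6D$. A \emph{bundle} is a class of the equivalence relation on the hyperplanes of $Z$ generated by $\beta_i\sim\beta_{i+M}$, for all lines $(\beta_i)$ in $\mathcal{L}$ and all $i\in\mathbb{Z}$. We denote by $\Hull(\F)$ the convex hull of the carriers of the members of a bundle $\F$.
\end{definition}

\begin{lemma}\label{lem:Tree}
Let $e\neq e'$ belong to the same bundle. There is a line $L=(\beta_i)$ with $\beta_0=e$ such that $e'$, and all the members of the lines other than $L$ that contain $e'$, lie beyond $\beta_{M-2D}$.
\end{lemma}

\begin{proof}
Take a shortest sequence $e=e_0,\dots,e_n=e'$ in which $e_{j-1}$ and $e_j$ lie in a line $L_j$ with gap a non-zero multiple of $M$. Then $L_j\neq L_{j+1}$. Let $b_j\in L_j$ lie between $e_{j-1}$ and $e_j$, with gap $2D$ from $e_j$, and let $U_j$ be its halfspace containing $e_j$. By Lemma~\ref{lem:Diverge}, all the lines containing $e_j$, except $L_j$, lie in $U_j$. In particular, $b_{j+1}$ lies in $U_j$. The gap from $e_j$ to $b_{j+1}$ is at least $M-2D\geq2D$, so the same lemma shows that $b_j$ lies outside $U_{j+1}$. Hence $U_{j+1}\subset U_j$.

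\medskip\noindent
Thus $e'$ and the lines containing it, except $L_n$, lie in $U_n\subset U_1$. If $n\geq2$, then $L_n$ lies in $U_{n-1}\subset U_1$ as well. So $L=L_1$ works.
\end{proof}

\begin{prop}\label{prop:Hull}
Let $\F$ be a bundle, let $v\in\Hull(\F)$, and let $e\in\F$ minimise $d(v,e)$. Then $d(v,e)\leq M\dim Z$. Moreover, for every $e'\in\F\setminus\{e\}$, some line containing $e$ has at least $D$ members separating $v$ from $e'$.
\end{prop}

\begin{proof}
We first locate $v$ along the lines containing $e$.

\begin{claim}\label{claim:Sink}
If $L=(\beta_i)$ is a line with $\beta_0=e$, then $v$ lies before $\beta_{M/2}$.
\end{claim}

\noindent
Suppose not. Then fewer members of $L$ separate $v$ from $\beta_M$ than from $\beta_0$. Let $f\notin L$ separate $v$ from $\beta_M$. It has an edge beyond $\beta_{M/2}$. If it were transverse to $\beta_0$, it would be transverse to $\beta_0,\dots,\beta_{M/2}$, hence to $\beta_M$, which is absurd. As $f$ does not separate $\beta_0$ from $\beta_M$, it separates $v$ from $\beta_0$. So $d(v,\beta_M)<d(v,e)$ although $\beta_M\in\F$. This proves Claim~\ref{claim:Sink}.

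\medskip\noindent
Given $e'\in\F\setminus\{e\}$, let $(\beta_i)$ be the line provided by Lemma~\ref{lem:Tree}. The hyperplanes $\beta_{M/2},\dots,\beta_{M-2D}$ separate $v$ from $e'$, and there are more than $D$ of them. This is the second assertion.

\medskip\noindent
Now let $f$ separate $v$ from $e$. We show that $f$ lies in a line containing $e$. Suppose not. Since $f$ crosses $\Hull(\F)$, it crosses the carrier of a member of $\F$ or separates two members. In the latter case, it separates two members that lie in a common line, so it belongs to that line. In all cases, there is $e'\in\F$ such that $f$ equals $e'$, is transverse to $e'$, or lies in a line containing $e'$. Necessarily $e'\neq e$. Let $L=(\beta_i)$ be given by Lemma~\ref{lem:Tree}, and note that $f\notin L$. The carrier of $f$ has a vertex beyond $\beta_{M-2D}$. It also has a vertex before $\beta_{M/2}$, because $f$ separates $v$ from $e$. So $f$ is transverse to more than $D$ members of $L$, hence to $e$, a contradiction.

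\medskip\noindent
Finally, consider a chain separating $e$ from $v$. Its last member lies in a line containing $e$, with gap less than $M/2$ from $e$ by Claim~\ref{claim:Sink}. The other members separate it from $e$, so the chain has fewer than $M/2$ members. The first assertion follows.
\end{proof}

\noindent
A bundle $\F$ defines a bipartition of the vertices of $Z$: put $x$ and $y$ on the same side when $|\Sep(x,y)\cap\F|$ is even. The endpoints of an edge are separated by exactly one bundle, so distinct bundles give distinct bipartitions. Let $Z_M$ be the resulting cubulation. Its hyperplanes are the bundles, and the canonical map $Z\to Z_M$ sends edges to edges. Every group acting on $Z$ and preserving $\mathcal{L}$ acts on $Z_M$, and the map is equivariant.

\begin{lemma}\label{lem:Meet}
If two bundles $\F,\F'$ are transverse in $Z_M$, then $\Hull(\F)\cap\Hull(\F')\neq\emptyset$.
\end{lemma}

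\begin{proof}
Otherwise some hyperplane of $Z$ separates the hulls. Its halfspace containing $\Hull(\F')$ is crossed by no member of $\F$, so it lies in one side of $\F$. Likewise, the other halfspace lies in one side of $\F'$. These two sides cover $Z$, so their complements are disjoint.
\end{proof}

\section{Cocompact cubulations}\label{section:Cocompact}

\begin{definition}
A \emph{frame} of a flat is a set of its lines whose normal directions form a basis of the corresponding Euclidean space. A \emph{framing} is a choice of a frame for every flat. Given a framing, an affine line is \emph{good} if it belongs to the frame of its flat, and \emph{bad} otherwise.
\end{definition}

\noindent
A flat of rank two has no bad line. We shall apply the next proposition twice: once with $Z=X$, and once with $Z$ a right-angled Coxeter group.

\begin{prop}\label{prop:Cocompact}
Let $G\leq W$ be a finite-index subgroup preserving a framing. Let $Z$ be a finite-dimensional median graph containing $X$ as a convex subgraph, and suppose that the action of $G$ on $X$ extends to $Z$. Let $\mathcal{L}$ be a $G$-invariant $D$-thin family of lines in $Z$, with $D\geq D_0$, such that
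\begin{itemize}
\item[$(\ast)$] $\mathcal{L}$ contains the bad lines, and every line of $\mathcal{L}$ with at least $D$ members crossing $X$ is a bad line.
\end{itemize}
Then, for every sufficiently large even $M$, the map $W\to Z_M$ is injective, and $G$ acts properly and cocompactly on the convex hull $Y$ of its image.
\end{prop}

\begin{proof}
Coordinates along a frame determine an alcove up to bounded error, and there are finitely many types of framed flats. So there is $A\geq1$ such that, for all chambers $x,y$ and every flat $P$, the number $n_P$ of walls of $P$ in $\Sep(x,y)$ satisfies
$$n_P\leq A\left(1+\max\{|\Sep(x,y)\cap L| : L\text{ a good line of }P\}\right).$$
Take $M$ even with $M-2D\geq2A(4D+1)$.

\begin{claim}\label{claim:Proper}
Any two chambers $x,y$ are separated by at least $d(x,y)/(1+2A)$ bundles.
\end{claim}

\noindent
Write $\Sep=\Sep(x,y)$. Call $e\in\Sep$ \emph{lonely} if no other member of its bundle lies in $\Sep$. Lonely walls give distinct bundles separating $x$ from $y$; let $\ell$ be their number. If $e\in\Sep$ is not lonely, Lemma~\ref{lem:Tree} gives a line of $\mathcal{L}$ that contains $e$ and has at least $M-2D$ members in $\Sep$. By $(\ast)$, it is a bad line. Calling a flat $P$ \emph{long} when $n_P\geq M-2D$, we get
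$$|\Sep|\leq\ell+\sum_{P\text{ long}}n_P.$$

\noindent
Say that $e$ is \emph{deep} in an affine line $L$ if $e\in L$ and $\Sep$ contains all the walls of $L$ with gap at most $2D$ from $e$. Then $x$ and $y$ are separated from $e$ by the two walls of $L$ with gap $2D$. Let $L'\neq L$ be an affine line containing $e$, and let $e'\in L'$ have gap at least $2D$ from $e$. By Lemma~\ref{lem:Diverge}, applied to the family of all affine lines, $e'$ lies between these two walls, and both of them lie on the same side of $e'$ as $e$. So $e'\notin\Sep$, and hence $|\Sep\cap L'|<4D$. It follows that a wall is deep in at most one affine line, and that a wall which is deep in a good line is lonely.

\medskip\noindent
A long flat $P$ has a good line with at least $n_P/A-1-4D\geq n_P/(2A)$ deep walls. Therefore $\sum_{P\text{ long}}n_P\leq2A\ell$, which proves Claim~\ref{claim:Proper}.

\medskip\noindent
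So $W\to Z_M$ is an injective quasi-isometric embedding, and $G$ acts properly on $Y$. The hyperplanes of $Y$ are the bundles containing a wall of $X$.

\begin{claim}\label{claim:Cubes}
There is $R'$ such that, for all pairwise transverse hyperplanes $\F_1,\dots,\F_j$ of $Y$, some chamber is within distance $R'$ of a wall of $X$ in each $\F_i$.
\end{claim}

\noindent
By Lemma~\ref{lem:Meet} and the Helly property, some vertex $v\in X$ lies in all the $\Hull(\F_i)$. Let $e_i\in\F_i$ be nearest to $v$. By Proposition~\ref{prop:Hull}, $d(v,e_i)\leq R:=M\dim Z$. Moreover $e_i$ is a wall of $X$. Indeed, let $e'\in\F_i$ be a wall of $X$. If $e'\neq e_i$, some line of $\mathcal{L}$ containing $e_i$ has $D$ members separating $v$ from $e'$. These cross $X$, so the line is a bad line by $(\ast)$.

\medskip\noindent
Now consider all tuples $(x,v,e_1,\dots,e_j)$ in which $x$ is a chamber, $v$ is a vertex of $X$, and each $e_i\in\F_i$ is a wall of $X$ with $d(v,e_i)\leq R$. Choose one with $d(x,v)$ minimal. Let $K'$ be given by Proposition~\ref{prop:Escape} for $R$ and $K=NM$. Suppose that $d(x,v)>K'$, and let $P$ be the resulting flat. None of the $e_i$ is outer.

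\medskip\noindent
The good lines of $P$ have independent normals, so some alcove has the same good coordinates as $v$. Choose $t\in P$ such that $tx$ has the coordinates of this alcove. Shift each bad coordinate of $v$ by a multiple of $M$ to bring it within $M$ of that of $tx$, and call the resulting vertex $v'$. If $e_i$ lies in a bad line of $P$, shift it along this line by the same amount; otherwise leave it unchanged. This gives a wall $e_i'\in\F_i$, and $d(v',e_i')=d(v,e_i)$ by Lemma~\ref{lem:Flat}. At most $NM$ walls of $P$ separate $tx$ from $v'$, and the other walls separating them are those in $\Sep(x,v)$. So $d(tx,v')<d(x,v)$, a contradiction. This proves Claim~\ref{claim:Cubes} with $R'=R+K'$.

\medskip\noindent
Since $X$ is locally finite and $G$ has finitely many orbits of chambers, families of pairwise transverse hyperplanes of $Y$ have bounded size and fall into finitely many $G$-orbits. So $Y$ is finite-dimensional. Every vertex then lies in a maximal cube, and a maximal cube is determined by the hyperplanes crossing it. Hence the action is cocompact.
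\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Equivariant}]
In a flat $P$ of type $\widetilde{B}_n$ or $\widetilde{C}_n$, the lines parallel to the coordinate hyperplanes form a $P$-invariant frame. The normaliser of $P$ is the product of $P$ with its centraliser \cite[Lemma~2.1]{CMa}, so it preserves this frame. Choosing such a frame for one flat in each conjugacy class and translating, we obtain a $W$-invariant framing. Apply Proposition~\ref{prop:Cocompact} with $G=W$, $Z=X$, and $\mathcal{L}$ the family of bad lines. For the last assertion, $\widetilde{C}_2$ is the only even irreducible affine type of rank $\geq3$.
\end{proof}

\section{Virtual specialness}\label{section:Special}

\noindent
We want to apply Proposition~\ref{prop:Cocompact} inside a right-angled Coxeter group, to all the translates of the bad lines. The difficulty is to ensure $(\ast)$: such a translate must not be a good line, nor run along $X$ in some other way.

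\paragraph{Congruence subgroups.}
Let $\mathcal{O}$ be the ring generated by the numbers $2B(\alpha_s,\alpha_t)$. These are algebraic integers, so $\mathcal{O}$ is a finitely generated abelian group. Let $F\subset\mathcal{O}$ be the set of values of $2B$ on pairs of roots whose walls are equal, transverse, or disjoint and separated by at most one wall. It is finite by Corollary~\ref{cor:Pairs}. It contains all the values of $2B$ on pairs of roots of a flat. Choose $q\geq2$ such that $F$ injects into $\mathcal{O}/q\mathcal{O}$.

\medskip\noindent
By residual finiteness and Corollary~\ref{cor:Pairs}, there is a finite-index normal subgroup $G_0\lhd W$ that acts trivially on $\bigoplus_s(\mathcal{O}/q\mathcal{O})\alpha_s$ and contains no product $r_er_f$ with $e,f$ disjoint and in contact. For all roots $\alpha,\beta$ and all $g,h\in G_0$, we have:
\begin{equation}\label{eq:Rigid}
\text{if $2B(\alpha,\beta)$ and $2B(g\alpha,h\beta)$ both lie in $F$, then they are equal.}
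\end{equation}
Call a subgroup \emph{admissible} if it is normal of finite index in $W$ and contained in $G_0$. For an admissible $G$ and a set of walls $A$, let $[A]_G$ be the set of $G$-orbits meeting $A$. We also write $[P]_G$ when $A$ is the set of walls of a flat $P$. The $G$-orbit of a wall $e$ determines $r_e$ modulo $G$.

\medskip\noindent
Let $G$ be admissible and $g\in G$. By \eqref{eq:Rigid}, $B(\alpha,g\alpha)=1$ whenever $2B(\alpha,g\alpha)\in F$. This has the following consequences.
\begin{itemize}
\item No element of $G$ sends a root to its opposite, or a wall to a transverse wall. In particular, we can fix a $G_0$-invariant choice of a \emph{preferred} root for each wall.
\item Two walls of a flat $P$ in the same $G$-orbit lie in the same line, and their preferred roots are nested. The group $G\cap P$ acts on the Euclidean space of $P$ by translations.
\item The action of $G$ on $X$ is special, as in \cite{HW10}. Indeed, disjoint walls $e,f$ in contact lie in distinct orbits since $r_er_f\notin G$, and they have no transverse translates by \eqref{eq:Rigid}.
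\end{itemize}

\paragraph{Choosing the framing.}
The next lemma shows that good and bad lines can be told apart in a finite quotient.

\begin{lemma}\label{lem:Framing}
There exist an admissible subgroup $G$ and a $G$-invariant framing such that any two affine lines $L,L'$ with $[L]_G=[L']_G$ are both good or both bad.
\end{lemma}

\begin{proof}
Let $A$ be a non-empty union of lines of a flat $P$. Let $A^+$ be the union of the lines of $P$ whose normal is not orthogonal to all the normals of $A$. Then $A\subset A^+$. As $P$ is irreducible, equality holds only when $A$ consists of all the walls of $P$.

\begin{claim}\label{claim:Spread}
Every admissible $G$ contains an admissible $G'$ such that, for any two such unions $A,A'$ in any flats, $[A]_{G'}=[A']_{G'}$ implies $[A^+]_G=[A'^+]_G$.
\end{claim}

\noindent
For $g\in G$ and a chamber $x$, let $\kappa(g)$ be the formal sum of the $G$-orbits of the walls in $\Sep(x,gx)$, each counted positively if $gx$ lies in its preferred root and negatively otherwise. This does not depend on $x$, and defines a homomorphism $\kappa$ from $G$ to the free abelian group on the orbits of walls.

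\medskip\noindent
For $g\in G\cap P$, we compute $\kappa(g)$ with $x\in\Sigma_P$. If $g$ shifts a line $L$ of $P$ non-trivially, then $\Sep(x,gx)\cap L$ is a fundamental domain for $\langle g\rangle$ in $L$, so it meets all the orbits in $[L]_G$. No cancellation occurs, by the second item above. So the support of $\kappa(g)$ is the union of the $[L]_G$ over the lines shifted by $g$.

\medskip\noindent
Let $\langle A\rangle$ be the group generated by the reflections in the walls of $A$. The group $\langle A\rangle\cap G$ consists of translations in the span of the normals of $A$, and it contains a non-trivial translation along each of these normals. So the union of the supports of the elements of $\kappa(\langle A\rangle\cap G)$ is $[A^+]_G$. There are finitely many $G$-orbits of sets $A$. Hence there is an integer $m$ such that, for every $A$, this union of supports is unchanged by reduction modulo $m$. Let $G'$ be an admissible subgroup in the kernel of $\kappa$ modulo $m$.

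\medskip\noindent
If $[A]_{G'}=[A']_{G'}$, then $\langle A\rangle G'=\langle A'\rangle G'$, and so $(\langle A\rangle\cap G)G'=(\langle A'\rangle\cap G)G'$. Applying $\kappa$ modulo $m$ and taking supports proves Claim~\ref{claim:Spread}.

\medskip\noindent
Apply the claim $N$ times, starting from $G_0$. We obtain an admissible $G$ such that, for lines $L,L'$ of flats $P,P'$,
$$[L]_G=[L']_G\quad\Longrightarrow\quad[P]_{G_0}=[P']_{G_0}\ \text{ and }\ [L]_{G_0}=[L']_{G_0}.$$
Order the $G_0$-orbits of walls linearly. In each flat $P$, go through the orbits in $[P]_{G_0}$ in increasing order. Each of them meets a unique line of $P$; select this line if its normal is not in the span of the normals already encountered. The selected lines form a frame.

\medskip\noindent
The dimension of the span of the normals of some walls of $P$ is the rank of the Gram matrix of their preferred roots. By \eqref{eq:Rigid}, this matrix depends only on the $G_0$-orbits of the walls. So whether $L$ is selected depends only on $[P]_{G_0}$ and $[L]_{G_0}$. The framing is therefore $G_0$-invariant and has the required property.
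\end{proof}

\paragraph{Lines in the right-angled Coxeter group.}
Fix $G$ and a framing as in Lemma~\ref{lem:Framing}. Theorem~\ref{thm:HW} realises $X$ as a convex subgraph of a right-angled Coxeter group $Z=C(\Phi)$, on which $G$ acts through a homomorphism $G\to C(\Phi)$. The label of a wall of $X$ is its $G$-orbit. Let $\mathcal{L}$ be the family of all $C(\Phi)$-translates of bad lines.

\medskip\noindent
There are finitely many $G$-orbits of bad lines, and each bad line is shifted non-trivially by an element of $G$. So the sequences of labels along the lines of $\mathcal{L}$ have a common period $k\geq2$. Let $(\beta_i)$ be such a line, and let $(z_i)$ be a convex path in which the edge $[z_{i-1},z_i]$ is dual to $\beta_i$. The reflection of $C(\Phi)$ in $\beta_i$ is $\sigma_i=z_iz_{i-1}^{-1}$. By periodicity, the element
\begin{equation}\label{eq:Shift}
\tau=\sigma_k\cdots\sigma_1=z_kz_0^{-1}\quad\text{satisfies}\quad\tau\beta_i=\beta_{i+k}\ \text{ for all }i.
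\end{equation}

\begin{lemma}\label{lem:Thin}
For $D=\max(k,D_0)$, the family $\mathcal{L}$ is $D$-thin and satisfies $(\ast)$.
\end{lemma}

\begin{proof}
The members of a line that are transverse to a given hyperplane form an interval. So do those that belong to another line, and those that cross $X$. By \eqref{eq:Shift}, any $k$ consecutive members determine the line, and their reflections generate a group containing all the $\sigma_i$. Thinness follows, since a reflection commuting with $k$ consecutive $\sigma_i$ commutes with all of them.

\medskip\noindent
Let $L=(\beta_i)$ be a translate of a bad line $L_0$, and suppose that at least $D$ of its members cross $X$. Let $\beta_i,\beta_j$ be two of these, with gap $1$ or $2$. They are separated by at most one wall, and they lie in the same $G$-orbits as two walls of $L_0$. By \eqref{eq:Rigid}, $B$ takes the values $\pm1$ on their roots. By Theorem~\ref{thm:Caprace} with $n=1$, they lie in an affine line, which also contains any wall between them. Since two walls lie in at most one affine line, all the members of $L$ crossing $X$ are consecutive walls of a single affine line $L_1$.

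\medskip\noindent
In an affine line, the reflection in a wall exchanges its two neighbours. As $G$ is normal, the orbits of two consecutive walls therefore determine the orbits of all the others. So $[L_1]_G=[L_0]_G$, and $L_1$ is bad by Lemma~\ref{lem:Framing}. Now $L$ and $L_1$ belong to $\mathcal{L}$ and share at least $D$ members, so $L=L_1$.
\end{proof}

\paragraph{The embedding.}
We can now prove a precise form of Theorem~\ref{thm:Coxeter}. Let $U$ be the set of generators $u\in S$ such that $m_{us}\in\{2,\infty\}$ for all $s\neq u$. Such a generator is conjugate to no other generator. A wall has \emph{type} $u\in U$ if its reflection is conjugate to $u$, and \emph{type $\ast$} if its reflection is conjugate to no element of $U$.

\begin{thm}\label{thm:Precise}
There exist a finite-index subgroup $W_0\leq W$, a finite graph $\Psi$, and an injective map $f:W\to C(\Psi)$ sending edges to edges, with the following properties.
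\begin{itemize}
\item[(i)] The restriction $\rho$ of $f$ to $W_0$ is a homomorphism, $f$ is $\rho$-equivariant, and $\rho(W_0)$ acts cocompactly on the convex hull $Y$ of $f(W)$.
\item[(ii)] The vertices of $\Psi$ can be given types in $U\sqcup\{\ast\}$ so that $f$ sends an edge dual to a wall of a given type to an edge whose label has that type.
\item[(iii)] The map $f$ induces an injection from the walls with type in $U$ to the hyperplanes of $C(\Psi)$. It preserves separation of chambers, transversality, and disjointness.
\end{itemize}
\end{thm}

\begin{proof}
Apply Proposition~\ref{prop:Cocompact} to $Z=C(\Phi)$ and $\mathcal{L}$, with $M$ a large multiple of $2k$. Then $G$ acts properly and cocompactly on $Y\subset Z_M$, which is therefore locally finite. The whole group $C(\Phi)$ preserves $\mathcal{L}$, so it acts on $Z_M$.

\medskip\noindent
Let $\F$ be a bundle. By \eqref{eq:Shift}, its stabiliser $\stab(\F)\leq C(\Phi)$ acts transitively on $\F$. It contains the stabiliser of each member of $\F$, which acts cocompactly on the carrier of that member. By Proposition~\ref{prop:Hull}, $\stab(\F)$ acts cocompactly on $\Hull(\F)$.

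\medskip\noindent
Let $\F,\F'$ be hyperplanes of $Y$ in contact. Let $E$ be the set of $g\in C(\Phi)$ such that $g\F'=\F$, or such that $\F,\F'$ are disjoint while $\F,g\F'$ are transverse. Then $1\notin E$, and $E$ is a union of double cosets $\stab(\F)\,g\,\stab(\F')$. By Lemma~\ref{lem:Meet}, $g\,\Hull(\F')$ meets $\Hull(\F)$ for every $g\in E$. By cocompactness, only finitely many double cosets occur. So $E$ is closed by Theorem~\ref{thm:Reyes}, and some finite-index normal subgroup of $C(\Phi)$ is disjoint from $E$.

\medskip\noindent
Translating the pair $(\F,\F')$ conjugates $E$, and there are finitely many $G$-orbits of pairs in contact in $Y$. So a single finite-index normal subgroup is disjoint from all these sets $E$. Its preimage $W_0\leq G$ acts specially on $Y$. Let $f$ be the composition of $W\to Y$ with the convex embedding $Y\to C(\Psi)$ of Theorem~\ref{thm:HW}, based at the image of $1$. This gives (i).

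\medskip\noindent
A bad line belongs to a flat of rank $\geq3$. In the diagram of such a flat, every vertex meets an edge with a finite label $\geq3$, so all the walls of the flat have type $\ast$. Hence the label of a wall with type in $U$ occurs in no line of $\mathcal{L}$. Such a wall forms a bundle by itself, and this bundle defines the same bipartition of $Z$ as the wall. Give this bundle the type of the wall, and give type $\ast$ to all the other hyperplanes of $Y$. These types are $W_0$-invariant, and (ii) and (iii) follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Coxeter}]
The first assertion is Theorem~\ref{thm:Precise}(i). The group $C(\Psi)$ has a finite-index subgroup acting freely with a compact special quotient \cite{HW08}. Its intersection with $\rho(W_0)$ acts freely and cocompactly on $Y$. The quotient admits a local isometry to a special cube complex, so it is special.
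\end{proof}

\section{Proof of the main theorem}\label{section:Proof}

\noindent
Let $\Pi=\Pi(\Gamma,\mathcal{G},\lambda)$ be a periagroup. Suppose that $V(\Gamma)=V_\ast\sqcup U$, where the vertex-groups indexed by $V_\ast$ have order two and all the edges meeting $U$ have label $2$. Let $W_\ast$ be the Coxeter group defined by the labelled subgraph on $V_\ast$. For $u\in U$, let $W_u\leq W_\ast$ be generated by the neighbours of $u$ in $V_\ast$.

\medskip\noindent
Define a graph $\Theta$ whose vertices are the pairs $(u,wW_u)$ with $u\in U$ and $w\in W_\ast$. Two vertices $(u,wW_u)$ and $(u',w'W_{u'})$ are adjacent when $u,u'$ are adjacent in $\Gamma$ and the two cosets meet. Let $\Theta\mathcal{G}$ be the graph product with a copy of $G_u$ at each vertex $(u,wW_u)$. The group $W_\ast$ acts on it by permuting the vertex-groups. The following splitting is essentially in \cite[\S5]{Gen24}.

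\begin{lemma}\label{lem:Split}
There is an isomorphism $\Theta\mathcal{G}\rtimes W_\ast\to\Pi$ that is the natural map on $W_\ast$ and sends the vertex-group at $(u,wW_u)$ to $wG_uw^{-1}$.
\end{lemma}

\begin{proof}
The map is well defined because $W_u$ commutes with $G_u$ in $\Pi$, and because every edge of $\Theta$ is a translate of an edge joining some $(u,W_u)$ to some $(u',W_{u'})$. Conversely, $W_\ast$ and the vertex-groups at the $(u,W_u)$ satisfy the defining relations of $\Pi$, which gives the inverse map.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Let $U$ be the set of vertices of $\Gamma$ all of whose edges have label $2$, and let $V_\ast$ be its complement. If $V_\ast$ is empty, then $\Pi$ is already a graph product. So assume that it is not; then $\mathcal{G}$ contains a group of order two. Let $W$ be the Coxeter group defined by $(\Gamma,\lambda)$, and let $W_0,\Psi,f,\rho,Y$ be given by Theorem~\ref{thm:Precise}. For $p\in V(\Psi)$, set $H_p=G_u$ if $p$ has type $u$, and $H_p=\mathbb{Z}/2\mathbb{Z}$ if $p$ has type $\ast$. Let $C_\ast\leq C(\Psi)$ be generated by the vertices of type $\ast$. Applying Lemma~\ref{lem:Split} four times, we obtain
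$$\Pi=\Theta\mathcal{G}\rtimes W_\ast,\qquad W=C(\Theta)\rtimes W_\ast,\qquad\Psi\mathcal{H}=\Theta'\mathcal{H}\rtimes C_\ast,\qquad C(\Psi)=C(\Theta')\rtimes C_\ast.$$
The vertices of $\Theta'$ are the pairs $(p,yC_p)$, where $p$ has type in $U$, $y\in C_\ast$, and $C_p\leq C_\ast$ is generated by the neighbours of $p$ of type $\ast$.

\medskip\noindent
The second splitting identifies the vertices of $\Theta$ with the walls of $W$ dual to the edges $[w,wu]$, for $w\in W_\ast$ and $u\in U$. Two such walls are transverse exactly when the vertices are adjacent, since non-adjacent generators of $C(\Theta)$ generate an infinite group. The fourth splitting gives the same description of $\Theta'$ in terms of hyperplanes of $C(\Psi)$. By Theorem~\ref{thm:Precise}(ii), $f(W_\ast)\subset C_\ast$. By (ii) and (iii), $f$ therefore identifies $\Theta$ with an induced subgraph of $\Theta'$. This identification preserves types and is equivariant under $W_1:=W_0\cap W_\ast$. Thus the finite-index subgroup
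$$\Pi^-:=\Theta\mathcal{G}\rtimes W_1\leq\Pi$$
embeds into $\Theta'\mathcal{H}\rtimes C_\ast=\Psi\mathcal{H}$, with image $\Theta\mathcal{G}\rtimes\rho(W_1)$.

\medskip\noindent
Let $Y_\ast=Y\cap C_\ast$, a convex subgraph of $C_\ast$. If $w\in W_0\setminus W_\ast$, some wall with type in $U$ separates $1$ from $w$, so $\rho(w)\notin C_\ast$ by (ii) and (iii). Hence $\rho(W_0)\cap C_\ast=\rho(W_1)$. Two vertices of $Y_\ast$ in the same $\rho(W_0)$-orbit differ by an element of this intersection, so $\rho(W_1)$ has finitely many orbits of vertices in $Y_\ast$. Consequently, $\Pi^-$ acts with finitely many orbits on
$$\Omega:=\Theta\mathcal{G}\cdot Y_\ast\subset\Psi\mathcal{H}.$$

\begin{claim}\label{claim:Gated}
The subgraph induced by $\Omega$ is gated.
\end{claim}

\noindent
The group $\Theta\mathcal{G}$ is generated by elements $yay^{-1}$ with $y\in f(W_\ast)\subset Y_\ast$ and $a$ in a vertex-group. Such an element sends $y$ to its neighbour $ya$, so $\Omega$ is connected. Let $z=gy$ with $g\in\Theta\mathcal{G}$ and $y\in Y_\ast$, and let $a\in H_p\setminus\{1\}$. The semidirect product decomposition shows that:
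\begin{itemize}
\item if $p$ has type $\ast$, then $za\in\Omega$ if and only if $ya\in Y_\ast$;
\item otherwise, $za=g(yay^{-1})y$ lies in $\Omega$ if and only if $(p,yC_p)$ is a vertex of $\Theta$.
\end{itemize}
Condition (G1) follows at once. In (G2), if $p$ and $q$ both have type $\ast$, we use the convexity of $Y_\ast$. Otherwise, we may assume that $p$ has type in $U$. Multiplying $z$ on the right by $b\in H_q$ either leaves $y$ unchanged or multiplies it by an element of $C_p$. So the vertex $(p,yC_p)$ is unchanged, and $zab=zba\in\Omega$. This proves Claim~\ref{claim:Gated}.

\medskip\noindent
Thus $\Pi^-$ is gated-cocompact in $\Psi\mathcal{H}$, and it is a virtual retract by Lemma~\ref{lem:Retract}.
\end{proof}

\end{document}
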